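\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\E{\mathbb E}
\def\pa{\partial}
\def\na{\nabla}
\def\cA{\mathcal A}
\def\cG{\mathcal G}
\def\cR{\mathcal R}
\def\cU{\mathcal U}
\def\vt{\vartheta}
\def\vs{\varsigma}
\def\ur{\underline r}
\def\tu{\widetilde u}
\def\ls{\lesssim}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Transition threshold for rough perturbations]{Transition threshold for the 3D Couette flow in $L^\infty$ and in spaces of negative regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the 3D Couette flow on $\T\times\R\times\T$ is stable under all perturbations with $\|u_0\|_{L^\infty}\le c_0\mathrm{Re}^{-1}$. No derivative and no spatial decay is required. More generally, the transition threshold exponent is exactly $1+s/3$ in $B^{-s}_{\infty,\infty}$, $0<s<1$, and exactly $4/3$ in the Koch--Tataru space $bmo^{-1}$. It is at most $1+\frac1{3p}$ in $L^p$, $p\ge3$. The streamwise dependence of the solution decays like $\exp(-c\min(\mathrm{Re}^{-1/2}t^{3/2},t))$.
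\end{abstract}

\maketitle

\section{Introduction}

We study the incompressible Navier--Stokes equations with viscosity $\nu=\mathrm{Re}^{-1}\in(0,1]$ near the Couette flow $(y,0,0)$. The domain is $\T\times\R\times\T$, where $\T=\R/\mathbb Z$. The perturbation $u=(u^1,u^2,u^3)$ solves
\begin{equation}\label{NS}
\pa_tu+y\pa_xu-\nu\Delta u+u^2e_1+\na\mathsf p=-u\cdot\na u,\qquad \dv u=0,\qquad u(0)=u_0.
\end{equation}

The Couette flow is linearly stable, but the perturbations that it tolerates shrink as $\nu\to0$. The threshold problem \cite{TTRD,BGM4} asks how fast they shrink. We use the following form of it.

\smallskip
{\it Given a norm $X$, find the infimum $\beta(X)$ of the numbers $\beta$ with this property: if $\|u_0\|_X=o(\nu^\beta)$ as $\nu\to0$, then the solution is global for small $\nu$ and $\sup_{t\ge1}\|u(t)\|_{L^\infty}=o(1)$.}
\smallskip

The main earlier results in this domain are:
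\begin{itemize}
\item $\beta\le1$ in Gevrey classes, and $\beta\le\frac32$ in $H^s$ for $s>\frac92$, by Bedrossian, Germain and Masmoudi \cite{BGM1,BGM3};
\item $\beta\le1$ in $H^2$, by Wei and Zhang \cite{WZ}.
\end{itemize}
The $H^2$ result has been extended to a no-slip channel \cite{CWZ} and, under a low frequency condition, to $\T\times\R^2$ \cite{CYY}. Steady states near the Couette flow in a channel are presented in \cite{BGIY}. For low regularity thresholds in 2D, see \cite{MZ,LMZ}.

Smallness in $H^2$ gives little room to oscillating perturbations. Yet oblique waves tilted against the shear are strongly amplified \cite{FI}, and they play a central role in the formal and numerical studies of transition \cite{Cha,DMBH}. It is therefore natural to ask whether a bound on the amplitude alone gives stability. We show that it does. We also determine the threshold for all H\"older regularities between $0$ and $-1$.

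Let $E=L^p(\R_y;L^q(\T^2_{x,z}))$, and define
\[
\|f\|_{X^s_{p,q}}=\sup_{0<\lambda\le1}\lambda^s\|e^{\lambda^2\Delta}f\|_E,\qquad
\|f\|_{bmo^{-1}}^2=\sup_{0<\lambda\le1}\sup_{B_\lambda}\lambda^{-3}\int_0^{\lambda^2}\!\!\int_{B_\lambda}|e^{t\Delta}f|^2,
\]
where $B_\lambda\subset\R^3$ is a ball of radius $\lambda$. Thus $X^0_{p,q}=E$, and $X^s_{p,p}=B^{-s}_{p,\infty}$ for $s>0$. We write
\[
\bar f=\int_\T f\,dx,\qquad f_{\ne}=f-\bar f,\qquad f_{00}=\int_{\T^2}f\,dxdz,\qquad \sigma(t)=\Big(\frac{\nu t}{1+\nu t}\Big)^{1/2}.
\]

\begin{Theorem}\label{main}
Let $X=X^s_{p,q}$ with $0\le s<1$, $2\le p,q\le\infty$ and $s+\frac1p+\frac2q\le1$, or let $X=bmo^{-1}$ and $(s,p,q)=(1,\infty,\infty)$. Put $\alpha=\frac13(s+\frac1p)$. There are $c_0,c,C>0$, depending only on $X$, with the following property. If $\dv u_0=0$, $(u_0^2)_{00}=0$ and
\[
\epsilon:=\nu^{-1-\alpha}\|u_0\|_X\le c_0,
\]
then the mild solution of \eqref{NS} is global and smooth for $t>0$. For $t\ge1$ it satisfies
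\begin{gather}
\sigma(t)^{-1}\|u(t)\|_{L^\infty}+\|\na u(t)\|_{L^\infty}\le C\epsilon,\label{m1}\\
e^{ct\sigma(t)}\|u_{\ne}(t)\|_{W^{1,\infty}}+e^{\nu t}\|u(t)-u_{00}(t)\|_{W^{1,\infty}}\le C\epsilon.\label{m2}
\end{gather}
\end{Theorem}

\begin{Theorem}\label{sharp}
There are $\nu_0,\epsilon_0,c,C>0$ such that, for each $\nu\le\nu_0$, there is a smooth divergence free field $\phi$ with $\bar\phi=0$,
\[
\|\phi\|_{X^s_{\infty,\infty}}\le C\nu^{1+s/3}\quad(0\le s<1),\qquad\|\phi\|_{bmo^{-1}}\le C\nu^{4/3},
\]
for which the solution with $u_0=\epsilon\phi$ satisfies $\|u(1/\nu)\|_{L^\infty}\ge c\epsilon^2$ whenever $0<\epsilon\le\epsilon_0$.
\end{Theorem}

We add some comments.

\begin{itemize}
\item[1.] The two theorems give
\[
\beta(L^\infty)=1,\qquad\beta(B^{-s}_{\infty,\infty})=1+\tfrac s3\quad(0<s<1),\qquad\beta(bmo^{-1})=\tfrac43,
\]
and $\beta(L^p)\le1+\frac1{3p}$ for $p\ge3$. The condition $s+\frac1p+\frac2q\le1$ is the usual scaling condition of the local theory.

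\item[2.] The hypothesis $\|u_0\|_{H^2}\le c_0\nu$ of \cite{WZ} is weakened to $\|u_0\|_{L^\infty}\le c_0\nu$, and even to $\sup_y\|u_0(\cdot,y,\cdot)\|_{L^2(\T^2)}\le c_0\nu$. For example, a wave packet of unit extent, amplitude $c_0\nu$ and frequency $\nu^{-1/3}$ is allowed. Its $H^s$ norm is of order $\nu^{1-s/3}\gg\nu$ for every $s>0$.

\item[3.] Our conclusions are in sup norms, since the data need not decay. For $t\gg\nu^{-1/3}$ and small $\nu$, the rate in \eqref{m2} is faster than the rate $e^{-2\nu^{1/3}t}$ of \cite{WZ}. The flux $(u_0^2)_{00}$ is a constant, and it vanishes automatically if $p<\infty$.

\item[4.] Optimality refers to the definition of $\beta$ above. In Theorem \ref{sharp} the deviation from the Couette flow is bounded below independently of $\nu$, but the solution later relaxes to a shear flow. For $p<\infty$ we do not prove that the exponent is optimal.
\end{itemize}

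The proof does not use the adapted coordinates and good unknowns of \cite{WZ}. It builds on the following known ideas. Complex translations are a standard way to prove analyticity \cite{GK}, and our choice of direction is related to the vector fields used for kinetic equations in \cite{CLX}. We measure time regularity along the linear flow, as in \cite{Bou}, and use a variant of velocity averaging \cite{GLPS}. The local theory follows \cite{Kato,KT}. The lower bound comes from the second Picard iterate, as in \cite{BT,BP}.

\medskip
\noindent{\bf Notations.} The variables dual to $(x,y,z)$ are $\xi=(k,\eta,l)$, with $k,l\in2\pi\mathbb Z$. We put $h=(k^2+l^2)^{1/2}$ and identify symbols with Fourier multipliers. We call $\bar f$ the zero mode and $f_{00}$ the mean. The operators $P_K$, $K\in\{0,1,2,4,\dots\}$, form a smooth partition of unity, with $P_0f=\bar f$ and $|k|\sim K$ on the support of $P_K$. Implicit constants depend only on $X$.

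We often use the Marcinkiewicz theorem for Hilbert space valued functions: an operator valued symbol with $\|M(l)\|+\|lM'(l)\|\le1$ is bounded on $L^{q_0}_z$, $1<q_0<\infty$. Every bound for a symbol or kernel below also holds after applying $l\pa_l$, with smooth cutoffs inserted when the frequencies are restricted. Functions may be complex valued.

\section{Key ingredients of the proof}

\subsection{Linear effects}
This subsection is motivation only. The shear moves a frequency along $\dot\eta=-k$. Call a wave incoming if $k\eta>0$ and outgoing if $k\eta<0$. The Orr and lift-up mechanisms amplify an incoming wave by a factor of up to $\nu^{-1/3}$, so amplitude $\nu$ becomes $\nu^{2/3}$. During their lifetime $\nu^{-1/3}$, two such waves create new waves and a zero mode of amplitude $\nu$. Thus the $L^\infty$ problem is critical for the nonzero modes as well as for the zero mode, and no logarithm can be lost. There are three difficulties.

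First, the streak $\bar u^1$ grows to size $\epsilon\sigma^2$. It is analytic in a strip of width $\sigma$, and a complex translation of that size produces the damping $\sigma|k|$. This is just enough to treat the streak as a perturbation.

Second, $u^2$ receives contributions from all the layers $y=\mathrm{const}$, and they can be summed only because they oscillate with different time frequencies. We therefore estimate $u^2$ with negative regularity in time.

Third, the Leray projection is unbounded on $L^\infty_y$, so the streak may exceed $\epsilon\sigma^2$ by a logarithm. The excess varies slowly in $y$. Hence it maps outgoing waves to almost outgoing waves, which are hardly amplified.

\subsection{Reformulation}
Let $L=\pa_t+y\pa_x-\nu\Delta$, and let $R$ be its inverse on functions vanishing for $t<1$. Then
\begin{equation}\label{comm}
\pa_yR=R\pa_y-\pa_xR^2,
\end{equation}
and $R$ preserves the property of having spectrum in $\{\eta\sgn k\le\lambda\}$. Suppose that $Lu+u^2e_1+\na\mathsf p=F$ and $\dv u=0$, with $u=F=0$ for $t<1$. Then
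\[
L\Delta u^2=-h^2F^2-\pa_y(\pa_xF^1+\pa_zF^3),\qquad L(\pa_zu^1-\pa_xu^3)=\pa_zF^1-\pa_xF^3-\pa_zu^2.
\]
We solve these equations in terms of $g=RF$. For later use we include a parameter $T$, which equals $1$ in the original variables. Put $\kappa=(T^{-2}k^2+l^2)^{1/2}$. Let $\cA$ and $\cA'$ be the convolutions in $y$ with $e^{-\kappa|y|}$ and $\sgn(y)e^{-\kappa|y|}$. Since $\Delta^{-1}=-\cA/(2\kappa)$, $\pa_y\cA=-\kappa\cA'$ and $\pa_y\cA'=2-\kappa\cA$, we get for $\kappa\ne0$
\begin{equation}\label{rep}
\begin{gathered}
G=\kappa^{-1}(\pa_xg^1+\pa_zg^3),\qquad u=u^I+\E Ru^2,\qquad\E=\kappa^{-2}(-l^2,0,kl),\\
2u^2=\kappa\cA g^2-\kappa\cA'G+\pa_x\cA RG,\qquad2u^*=\kappa\cA'g^2-\kappa\cA G+\pa_x\cA'RG,\\
u^I=\big(g^1-T^{-2}\kappa^{-1}\pa_xu^*,\ u^2,\ g^3-\kappa^{-1}\pa_zu^*\big),
\end{gathered}
\end{equation}
together with
\begin{equation}\label{dy}
\pa_yu^2=-\kappa(G+u^*),\qquad\pa_yu^*=\kappa(g^2-u^2)+\pa_xRG.
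\end{equation}
The mean is $u_{00}=(g^1_{00},0,g^3_{00})$. We write $u=\cU g$.

\subsection{Function spaces}
Fix the numbers
\[
a=\tfrac38,\quad b=\tfrac58,\quad\vt=\tfrac1{100},\quad\vs=\tfrac\vt8,\quad N=50,\quad\tfrac1{q_0}=\tfrac12-\alpha.
\]
Then $\alpha\le\frac13$ and $2\le q_0\le\min(q,6)$. Our Fourier weight is
\[
w=\exp\big(\tfrac12t\sigma(t)1_{k\ne0}+\nu t1_{h\ne0}\big)\cosh\Phi,\qquad\Phi=\sigma(t)\big(\eta+\tfrac13kt\big).
\]

Choose $\chi\in C_c^\infty(-1,1)$ whose integer translates sum to $1$. For $n\ge0$ let $\chi_n(t)=\chi(\log t+\nu t-n)$, and call its support the $n$-th block. Define $t_n$ by $\log t_n+\nu t_n=n$. To $n$ and $K$ we attach
\begin{gather*}
T=\frac{t_n}{1+\nu t_n},\qquad\sigma=\sqrt{\nu T},\qquad r=\sigma T,\qquad\ur=\min(1,r),\qquad\varrho=\max(T^{-1},\sigma),\\
\gamma=1+rK,\qquad\gamma_*=\min(\gamma,T),\qquad\omega=\min(1,r(1+K)).
\end{gather*}
We display the index $n$ only when several blocks occur. Note that $T_n\sim\min(e^n,\nu^{-1})$.

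In the $n$-th block we use the rescaled variables $((t-t_n)/T,x/r,y/\sigma,z/\sigma)$, and we multiply a quantity of \emph{type} $j$ by $T^{1-j}/\sigma$. The components $u^1,g^1$ have type $1$, while $u^2,u^3,g^2,g^3,G,u^*$ have type $0$. The type of $F^i$ is one less than that of $u^i$, and $R$ raises the type by one. After rescaling,
\[
L=\pa_t+y\pa_x-\na_T\cdot\na_T,\qquad\na_T=(T^{-1}\pa_x,\pa_y,\pa_z).
\]
The expression $u\cdot\na u$ keeps its form, and \eqref{comm}--\eqref{dy} hold with the present $T$. In terms of the original frequencies, $\kappa=\sigma h$. Put
\[
J=\Big(\frac{\varrho^2+\kappa^2}{1+\kappa^2}\Big)^{1/2}\sim\min(1,\varrho+\kappa).
\]
On the support of $P_K$, away from the mean, the rescaled frequencies satisfy
\begin{equation}\label{sym}
|k|\ls\gamma\omega,\qquad J\ls\kappa/\omega,\qquad\gamma_*/T\ls J,\qquad|k|/\kappa\ls\gamma_*/J.
\end{equation}
Indeed $\kappa\gtrsim\varrho\omega$, and the last bound follows from the first two and $|k|\le T\kappa$. If $K\ne0$, then $|k|\sim\gamma\omega$ and $\gamma\gtrsim\langle r\rangle$.

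Let $H^\mu_\gamma$ be the space of functions of the rescaled time with norm $\|\langle D_t/\gamma\rangle^\mu\cdot\|_{L^2}$. In the rescaled variables put $f^\sharp=f(t,x+ty,y,z)$ and
\begin{align*}
|f|_\mu&=\sup_{y_0}\Big\|\,\|f^\sharp\|_{L^2_xL^2_y(|y-y_0|\le1;\,H^\mu_\gamma)}\Big\|_{L^{q_0}_z},\\
\|f\|_{\mu,d}&=\sigma^{-1}\ur^\alpha\sum_{i+j\le N}\gamma^{N-i-j}\,\big|\pa_y^i\pa_z^jJ^d\chi_nwP_Kf\big|_\mu .
\end{align*}
Here $x$ and $z$ carry the probability measure. We call $d$ the \emph{degree}; a lower degree gives a stronger norm. We write $\|\cdot\|^\flat_{\mu,d}$ when $N$ is replaced by $N-1$, and $\|\cdot\|_{\mu,d;n}$ to display the block. Set
\[
\|f\|^+_{\mu,d}=\gamma\|f\|_{\mu,d}+\gamma^{\frac12}\|\na_Tf\|_{\mu-\frac12,d},\qquad
\|f\|^-_d=\gamma\|f\|^\flat_{a,d}+\gamma^{\frac12}\|f\|_{a-\frac12,d}.
\]
Since $\kappa/J\ls1+\kappa$, we have
\begin{equation}\label{pm}
\|\pa_yf\|^-_d+\|\pa_zf\|^-_{d-1}+\|\kappa f\|^-_{d-1}\ls\|f\|^+_{a,d}.
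\end{equation}
For a \emph{vector field with three components}, every norm is understood as follows:
\[
\|u\|_{\mu,d}=\gamma_*\|u^1\|_{\mu,d-1}+\|u^2\|_{\mu,d}+\|u^3\|_{\mu,d}.
\]
By \eqref{sym}, for each kind of norm,
\begin{equation}\label{GE}
\|G\|_{\mu,d}\ls\|g\|_{\mu,d},\qquad\|\E f\|_{\mu,d+1}\ls\gamma\|f\|_{\mu,d}.
\end{equation}

Let $\cG$ be the Banach space of fields $g$ vanishing for $t<1$, with norm $E_0+E_{\ne}$, where
\begin{align*}
E_0&=\sup_{n,\ K=0}\Big(\|g^2\|^+_{a,0}+\|g^3\|^+_{a,0}+\inf_{\bar g^1=g_a+g_b}\big(\langle r\rangle^{\frac12}\|g_a\|^+_{a,-1}+\|g_b\|^+_{b,-1}\big)\Big),\\
E_{\ne}&=\sup_{n,\ K\ne0}\Big(\|g\|^+_{a,\vt}+\omega^{\frac1{20}}\gamma\|\pa_x\cA RG\|_{-b,0}\Big).
\end{align*}

\subsection{Proof of Theorem \ref{main}}
If $(s,p,q)=(0,\infty,\infty)$, we replace $q$ by $2$, which weakens the hypothesis. The first proposition is stated in the original variables.

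\begin{Proposition}\label{local}
Under the assumptions of Theorem \ref{main}, the mild solution exists on $[0,3]$. For $1\le t\le2$, $\zeta\in\mathbb C^3$ with $|\zeta|\le10\sqrt\nu$, $f\in\{u,u\cdot\na u\}$ and all $K$,
\[
\nu^{\frac12}\|u(t,\cdot+\zeta)\|_{L^\infty}+\nu^{\frac s2}\|P_Kf(t,\cdot+\zeta)\|_E+\|P_Kf(t)\|_{X^s_{p,q}}\ls\|u_0\|_X.
\]
\end{Proposition}

Let $\chi_*(t)$ be smooth, equal to $0$ for $t\le1$ and to $1$ for $t\ge2$. Then $\chi_*u$ solves \eqref{NS} with zero data and the additional force
\[
F_0=\chi_*'u-(\chi_*-\chi_*^2)\,u\cdot\na u,
\]
which is supported in $1\le t\le2$.

\begin{Proposition}\label{data}
We have $\|RF_0\|_\cG\ls\epsilon$.
\end{Proposition}

\begin{Proposition}\label{bil}
We have $\|R(\cU g\cdot\na\,\cU\widetilde g)\|_\cG\ls\|g\|_\cG\|\widetilde g\|_\cG$.
\end{Proposition}

Proposition \ref{bil} is proved in Sections 3--6, and the other two in Section 7. If $c_0$ is small, the contraction principle gives a solution of
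\[
g=RF_0-R(\cU g\cdot\na\,\cU g),\qquad\|g\|_\cG\ls\epsilon.
\]
In Section \ref{ptw} we show that $\cU g$ is bounded and satisfies \eqref{m1}--\eqref{m2} for $t\ge2$. Bounded mild solutions are unique, so $\cU g=\chi_*u$ on $[0,3]$. Hence $\cU g$ continues $u$ to all times. For $1\le t\le2$ the estimates follow from Proposition \ref{local} and Cauchy's inequality. Smoothness is the usual regularity of bounded mild solutions. \qed

\section{Estimates for the linearized equation}

\subsection{The operator $R$}
Let $c_1>0$ be a small absolute constant.

\begin{Lemma}\label{mult}
Let $M(k,\eta,l)$ be operators between two Hilbert spaces of functions of $t$. Suppose that $M$ is holomorphic in the rescaled strip $|\mathrm{Im}\,\eta|\le c_1$, with $\|M\|+\|l\pa_lM\|\le1$ there. Then $f^\sharp\mapsto M(D)f^\sharp$ is bounded between the corresponding norms $|\cdot|$.
\end{Lemma}

\begin{proof}
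Apply Plancherel's theorem with the weights $e^{\pm c_1y}$. For fixed $l$, the part of $M$ acting between two unit intervals at distance $j$ has norm $O(e^{-c_1j})$, and so has the same part of $l\pa_lM$. Apply the Marcinkiewicz theorem and sum over $j$.
\end{proof}

A multiplier acts on $f^\sharp$ through its values along $\dot\eta=-k$. In the original variables, with $\sigma=\sigma(t)$,
\begin{equation}\label{Phi}
\dot\Phi=\frac{\dot\sigma}\sigma\Phi-\frac23\sigma k,\qquad0\le t\dot\sigma\le\frac\sigma2,\qquad t^2|\ddot\sigma|\ls\sigma.
\end{equation}
So the rescaled time derivatives of order $i\le2$ of $\tanh\Phi$ and $1/\cosh\Phi$ are $O(\gamma^i)$. By Lemma \ref{mult}, these two multipliers are bounded for $|\cdot|_\mu$, $|\mu|\le2$, on functions supported in a block.

\begin{Proposition}\label{R}
Let $f$ have type $j$, and let $|\mu|\le1$. Then
\begin{equation}\label{R0}
\|R\chi_mf\|^+_{\mu+1,0;n}\ls\mathsf e_{nm}\Big(\frac{T_m}{T_n}\Big)^{j+1}\Big(\frac{\ur_n}{\ur_m}\Big)^\alpha\|f\|_{\mu,0;m}.
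\end{equation}
Here $\mathsf e_{nm}=0$ for $m>n+3$, and $\mathsf e_{nm}=1$ otherwise. If $m<n-3$ and $f_{00}=0$, one can take $\mathsf e_{nm}=e^{-c\gamma_n-\nu(t_n-t_m)}$.
\end{Proposition}

\begin{proof}
Along $\dot\eta=-k$, the operator $wRw^{-1}$ is the forward inverse $\cR$ of $\pa_t+V$, where $V=\nu|\xi(t)|^2-\frac d{dt}\log w$.

{\bf Step 1.} We claim that, in the original variables,
\begin{equation}\label{coer}
V\ge\tfrac12\nu|\xi|^2+\tfrac14\sigma(t)|k|-C/t.
\end{equation}
We have $|\dot\sigma\Phi/\sigma|\le\frac14\nu\eta^2+\frac1{4t}+\frac16\sigma|k|$. The logarithmic derivative of the exponential factor in $w$ is at most $\frac18\sigma|k|+\nu h^2/(4\pi^2)$. If $\Phi\sgn k\ge2$, the remaining term $\frac23\sigma k\tanh\Phi$ of $V$ is at least $0.6\,\sigma|k|$, and \eqref{coer} follows.

Otherwise $\eta\sgn k<2/\sigma-|k|t/3$. Take $C_0$ large. Then either $\sigma|k|\le C_0/t$, or $|\eta|\ge|k|t/6$ and hence $\nu\eta^2\ge C_0\sigma|k|/36$. Both cases give \eqref{coer}.

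Now give $\eta$ an imaginary part of size at most $c_1/\sigma_n$. Up to the end of the $n$-th block, the same proof bounds $\mathrm{Re}\,V$ from below, with the additional error $-Cc_1^2/T_n$. The next two steps are uniform in this strip.

{\bf Step 2.} Let $|n-m|\le3$ and use the rescaled variables. The time interval is bounded. With $\mathsf a=\gamma+|\eta(t)|^2+\kappa^2$, \eqref{Phi} and \eqref{coer} give
\[
\mathrm{Re}\,V\ge c\,\mathsf a-C,\qquad|V|\ls\mathsf a,\qquad|V'|\ls\gamma\mathsf a,\qquad|\mathsf a'|\ls\gamma\mathsf a^{1/2}\le\mathsf a^{3/2}.
\]
For $\varphi=\cR f$ we obtain $(\mathsf a|\varphi|^2)'+c\,\mathsf a^2|\varphi|^2\le C\mathsf a|\varphi|^2+C|f|^2$. Hence $\mathsf a\cR$ and $\pa_t\cR$ are bounded on $L^2_t$. The identity $\cR\pa_t=\pa_t\cR+\cR V'\cR$ then shows that
\[
\mathsf a\cR:H^\mu_\gamma\to H^\mu_\gamma,\qquad\gamma\cR:H^\mu_\gamma\to H^{\mu+1}_\gamma
\]
are bounded for $\mu=\pm1$, and so for $|\mu|\le1$.

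The derivatives of order $i\le2$ of $\eta(t)\mathsf a^{-1/2}$, of $\kappa\mathsf a^{-1/2}$ and of the imaginary powers of $\mathsf a$ are $O(\gamma^i)$, with polynomial dependence on the power. By complex interpolation, $\gamma^{1/2}\na_T\cR:H^\mu_\gamma\to H^{\mu+1/2}_\gamma$ is bounded. Since $l\pa_l\cR=-2l^2\cR^2$, Lemma \ref{mult} applies. Finally, replacing $\pa_y$ by $\pa_y+t\pa_x$ in the definition of $\|\cdot\|_{\mu,d}$ gives an equivalent norm, and this derivative commutes with $wRw^{-1}$. This proves \eqref{R0} for $|n-m|\le3$.

{\bf Step 3.} Let $m<n-3$ and use the original variables. For $t$ in block $n$ and $t'$ in block $m$ we have $t-t'\gtrsim T_n$. If $h\ne0$, the kernel of $\cR$ satisfies
\begin{equation}\label{far}
\Big|\frac{w(t)}{w(t')}e^{-\nu\int_{t'}^t|\xi|^2}\Big|\ls\exp\Big(-c\gamma_n-c\nu(t-t')\big(|\xi(t)|^2+|\xi(t')|^2\big)-2\nu(t-t')\Big).
\end{equation}
For $t'\ge t/2$ this follows by integrating \eqref{coer}. For $t'<t/2$ it follows from
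\[
\Big|\frac{w(t)}{w(t')}\Big|\ls e^{\sigma(t)(|\eta(t)|+|k|t)+\nu(t-t')},\qquad\nu\int_{t'}^t\eta^2\gtrsim\sigma(t)^2(\eta(t)^2+k^2t^2).
\]
The bound \eqref{far} persists if we apply $T_n\pa_t$ twice, $T_m\pa_{t'}$ once and $l\pa_l$ once, or multiply by powers of $\gamma_n$ and $\sigma_n\xi(t)$. Thus $\chi_n\cR$ maps the functions of $H^{-1}_{\gamma_m}$ supported in block $m$ to $H^2_{\gamma_n}$, with norm $O(T_m\mathsf e_{nm})$. The same holds for its rescaled spatial derivatives.

Apply Lemma \ref{mult} with intervals of length $\sigma_n$. Since $q_0\ge2$, Minkowski's inequality bounds the averages over these intervals by those over intervals of length $\sigma_m$. The total prefactor in the norm of a quantity of type $j$ is $\nu^{-1}T^{-j}\ur^\alpha$, and \eqref{R0} follows.

On the mean, $R$ is given by the heat flow in $y$. The heat kernel translated by $\pm i\sigma(t)$, its rescaled derivatives, and the kernel of $1/\cosh(\sigma(t')\eta)$ are bounded in $L^1$. This gives \eqref{R0} with $\mathsf e_{nm}=1$.
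\end{proof}

\begin{Corollary}\label{cor}
Let $0\le d\le\vt$. If $f$ has type $j\ge0$ and $f_{00}=0$, then for $|\mu|\le1$, $\theta\in\{0,\frac1{20}\}$ and $0\le i\le2$,
\begin{equation}\label{R1}
\omega_n^\theta\gamma_n^i\|R\chi_mf\|^+_{\mu+1,d;n}\ls e^{-\frac25|n-m|}\omega_m^\theta\gamma_m^i\|f\|_{\mu,d;m}.
\end{equation}
If $F$ is a force and $K\ne0$, then
\begin{equation}\label{R2}
\|R\chi_mF\|^+_{a,d;n}\ls e^{-\frac1{12}|n-m|}\omega_m^{-\frac25}\|F\|_{-b,d;m}.
\end{equation}
\end{Corollary}

\begin{proof}
Only $m<n-3$ needs an argument, and then $\mathsf e_{nm}$ absorbs powers of $\gamma_n$. Let $\lambda=T_m/T_n$. We have $r_m/r_n=\lambda^{3/2}$ and $J_n/J_m\ls\lambda^{-1/2}$. Moreover $\lambda^ce^{-\nu(t_n-t_m)}\ls e^{-c(n-m)}$ for $0<c<1$. So \eqref{R1} follows from $1-\frac32(\frac13+\frac1{20})-\frac\vt2>\frac25$.

For the last two components in \eqref{R2}, use $\omega_m\ls\gamma_n\lambda^{3/2}$ and $\frac32(\frac25-\frac13)-\frac\vt2>\frac1{12}$. The norm of the first component contains the additional multiplier $\gamma_*/(TJ)$. Since $TJ\sim\min(T,\langle r\rangle+rh)$, we have
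\begin{equation}\label{TJ}
\frac{T_mJ_m}{T_nJ_n}\ls\Big(\frac{\langle r_m\rangle}{\langle r_n\rangle}\Big)^{2/3}\qquad(m\le n+3),
\end{equation}
and the same argument applies.
\end{proof}

\subsection{Averaging estimates}
From here to the end of Section 6 we use the rescaled variables.

\begin{Lemma}\label{avg}
Let $\cA_*\in\{\cA,\cA'\}$ and $f_{00}=0$. Then
\begin{equation}\label{A1}
\|\kappa\cA_*f\|^+_{a,d+\vs}\ls\omega^{-\vs}\|f\|^+_{a,d}.
\end{equation}
If $K\ne0$, then also
\begin{gather}
\|\kappa\cA_*f\|_{-b,0}\ls\omega^{-\vt}\|f\|_{a,\vt},\label{A2}\\
\|\pa_x\cA_*f\|_{-b,d}\ls\gamma\|f\|_{a+1,d},\qquad\|\pa_x\cA_*f\|^+_{a,1}\ls\gamma^2\|f\|_{a+1,\vt}.\label{A3}
\end{gather}
If in addition $f$ has spectrum in $\{\kappa\le\delta,\ \eta\sgn k\le\delta\}$, then
\begin{equation}\label{A4}
\|\pa_x\cA f\|_{-b,0}\ls(\delta/\omega)^\vt\gamma\|f\|_{a+1,0}.
\end{equation}
\end{Lemma}

\begin{proof}
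Let $\tau$ be dual to $t$. The norm of $f^\sharp$ in $H^\mu_\gamma$ corresponds to the weight $M(y)^\mu$, where $M(y)=\langle(\tau+ky)/\gamma\rangle$. By Galilean invariance we may assume that the output interval is $|y|\le1$.

Split the kernels smoothly into a part with $|y-y'|\le4$ and dyadic parts with $|y-y'|\sim D$. On the first part $M(y)\sim M(y')$, so Young's inequality in $y$ gives all the claims for it.

For a dyadic part with kernel bounded by $1$, the Cauchy--Schwarz inequality bounds the output by
\[
\Big(\int_{|y'|\sim D}M(y')^{-2\mu}dy'\Big)^{1/2}\Big(\int_{|y'|\sim D}M(y')^{2\mu}|\hat f(\tau,k,y',l)|^2dy'\Big)^{1/2}.
\]
Let $K\ne0$, $0\le\mu\ne\frac12$ and $\mu'\le\mu$. If $\omega D\le1$, all the weights are comparable. Otherwise, consider separately $|\tau|\ll|k|D$, $|\tau|\sim|k|D$ and $|\tau|\gg|k|D$. In every case
\[
M(0)^{\mu'}\Big(\frac1D\int_{|y'|\sim D}M^{-2\mu}\Big)^{1/2}\ls\langle\omega D\rangle^{-\mu}+\langle\omega D\rangle^{\mu'-\min(\mu,1/2)}.
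\]
The set $|y'|\sim D$ is covered by $O(D)$ unit intervals. The Marcinkiewicz theorem and Minkowski's inequality now show that the dyadic part maps $|\cdot|_\mu$ to $|\cdot|_{\mu'}$ with norm
\[
\ls D\big(\langle\omega D\rangle^{-\mu}+\langle\omega D\rangle^{\mu'-\min(\mu,1/2)}\big).
\]
For $K=0$ its norm is $O(D)$.

In the dyadic parts we let $\na_T$ fall on the kernel. By \eqref{sym}, the kernels and the resulting norms are as follows.
\[
\begin{array}{c|c|c|c}
&\text{kernel}&(\mu,\mu')&\text{norm}\\\hline
\eqref{A1}&J^\vs\kappa e^{-\kappa D}\ls(\omega D)^{-\vs}D^{-1}&(a,a)&(\omega D)^{-\vs}\\
\eqref{A2}&J^{-\vt}\kappa e^{-\kappa D}\ls D^{\vt-1}&(a,-b)&D^\vt\langle\omega D\rangle^{-a}\\
\eqref{A3},\text{ first}&|k|e^{-\kappa D}\ls\gamma\omega&(a+1,-b)&\gamma\omega D\langle\omega D\rangle^{-9/8}\\
\eqref{A3},\text{ second}&|k|J^{1-\vt}e^{-\kappa D}\ls\gamma(\omega D)^\vt D^{-1}&(a+1,a)&\gamma(\omega D)^\vt\langle\omega D\rangle^{-1/8}
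\end{array}
\]
Summing over $D$ gives \eqref{A1}--\eqref{A3}.

For \eqref{A4}, choose a Schwartz function $\psi$ with $\psi(0)=1$ and spectrum in $[2,3]$. Convolution with $\psi(\delta y\sgn k)$ annihilates $f$. So we may replace the kernel of $\cA$ by
\[
e^{-\kappa|y|}-\psi(\delta y\sgn k)=O\big((\delta|y|)^\vt\big).
\]
This multiplies the third row by $(\delta D)^\vt$, and the sum converges because $\vt<\frac18$.
\end{proof}

\section{Bilinear and velocity estimates}

\subsection{An anisotropic bilinear estimate}
In the next statement $f_1,f_2$ stand for $P_{K_1}f_1,P_{K_2}f_2$, and $\gamma_i,\omega_i$ are the parameters of $K_i$. The norms on the right are summed over the blocks $|m-n|\le2$, whose scales are comparable.

\begin{Proposition}\label{prod}
Let $d_1,d_2\le1$ with $d_1+d_2\in\{0,1\}$. Let $\mu_1,\mu_2\in[-b,1]\setminus\{\frac12\}$ with $\mu_1+\mu_2\ge0$. Then
\begin{equation}\label{P}
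\|f_1f_2\|_{-b,d_1+d_2-1}\ls\min(\omega,\omega_1,\omega_2)^{\frac12}\sum_{\{i,j\}=\{1,2\}}\gamma_i^{-10}\,\Theta_i\,\gamma^{(\frac12-\mu_i)_+}\|f_i\|^\flat_{\mu_i,d_i}\|f_j\|_{\mu_j,d_j}.
\end{equation}
Here $\Theta_i=\min(1,\langle r\rangle/\gamma_*)^{1/2}$ if $d_i\le0$, and $\Theta_i=1$ otherwise. The pair $(\mu_1,\mu_2)$ may be chosen differently in the two terms.

If $K_1=K_2=0$ and $(\mu_1,\mu_2)=(a,a-\frac12)$, the index $-b$ may be replaced by $-a$, and moreover
\begin{equation}\label{P0}
\|f_1f_2\|_{-a,0}\ls\omega^{\frac12}\varrho^{\frac14}\|f_1\|_{a,\vs}\|f_2\|_{a-\frac12,\vs}.
\end{equation}
If both factors have mean zero, the estimates for $(f_1f_2)_{00}$ gain the factor $e^{-\nu t_n}$.
\end{Proposition}

We call $f_i$ the \emph{tame} factor in the corresponding term of \eqref{P}.

\begin{proof}
{\bf Step 1.} The operators $e^{\pm\Phi}$ are complex translations, so they respect products. Also $e^{\pm\Phi}=(1\pm\tanh\Phi)\cosh\Phi$. The exponential factor of $w$ is submultiplicative, and it leaves a bounded function of $t$ with bounded rescaled derivatives. For the mean of a product of two mean-free factors, this function is $O(e^{-\nu t_n})$. We may therefore ignore $w$.

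Use the Leibniz rule and $\gamma\ls\gamma_1+\gamma_2$. In each term one factor, say $f_i$, carries at most $N/2$ derivatives and powers of $\gamma_i$ together. It can absorb one more derivative in $y$, two more in $z$, and the factor $\gamma_i^{20}$. We put it in $L^\infty_y$.

Since $\gamma_i^{-1}\ls\gamma_j/\gamma\ls\gamma_i$, we may measure $f_i$ in $H^{\mu_i}_1$ and $f_j$ in $H^{\mu_j}_\gamma$, at the cost of $\gamma_i^2$. Let $\rho=\min(1,\varrho+\sigma K)$. At a further cost of $\gamma_i^2$, we may replace $J$ by $(\rho+\pa_z)(1+\pa_z)^{-1}$ for $f_j$ and for the product, and by $(\varrho+\pa_z)(1+\pa_z)^{-1}$ for $f_i$.

{\bf Step 2.} With Lebesgue measure in the rescaled variable $z$, the prefactor of the norm is $\ur^{-1/2}\varrho^{-1/2-\alpha}$. The Cauchy--Schwarz inequality in the convolution over $k$, together with $\ur^{1/2}$, gives the factor
\[
\ur^{1/2}(1+\min(K,K_1,K_2))^{1/2}\ls\big(\gamma_i\min(\omega,\omega_1,\omega_2)\big)^{1/2}.
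\]
In the time variable we have
\[
\|ff'\|_{H^{-b}_\gamma}\ls\gamma^{(\frac12-\mu_i)_+}\|f\|_{H^{\mu_i}}\|f'\|_{H^{\mu_j}_\gamma}.
\]
Indeed, the part of $\hat f$ with $|\tau|\le\gamma$ has $L^1$ norm $\ls\gamma^{(1/2-\mu_i)_+}\|f\|_{H^{\mu_i}}$. The other part has norm $\ls\gamma^{-\mu_i}\|f\|_{H^{\mu_i}}$ in $H^{\mu_i}_\gamma$. For it we rescale the classical law $H^{\mu_1}\cdot H^{\mu_2}\subset H^{-b}$ on $\R$, which costs $\gamma^{1/2}$. For two zero modes we use $H^a\cdot H^{a-1/2}\subset H^{-a}$ instead.

{\bf Step 3.} It remains to multiply Hilbert space valued functions of $z$. Let $\|\cdot\|=\varrho^{-1/2-\alpha}\|\cdot\|_{L^{q_0}_z}$, $\Lambda=\rho+\pa_z$ and $\theta=(\varrho/\rho)^{1/2}$. Then $\theta\ls\min(1,\langle r\rangle/\gamma_*)^{1/2}$. The period in $z$ is $1/\sigma\gtrsim1/\rho$, so the kernel of $\Lambda^{-1}$ has norm $O(\rho^{-1/2-\alpha})$ in $L^{q_0'}$. Therefore
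\begin{equation}\label{Young}
\|\Lambda^{-1}f\|_{L^\infty_z}\ls\theta\|f\|,\qquad\|\Lambda^{-1}(ff')\|\ls\theta\|f\|\|f'\|.
\end{equation}
A function of degree $1$ has the form $\varphi_0+\Lambda^{-1}\varphi_1$ with $\varphi_0,\varphi_1$ of degree $0$. The norm of degree $-1$ is equivalent to $\|f\|+\|\Lambda^{-1}f\|$.

Let $f$ be the tame factor and $f'$ the other one, both of norm $1$. If $f$ has degree $0$, then $\|f\|_{L^\infty_z}\ls\varrho^{1/2}\ls\theta$. With \eqref{Young}, this proves the cases $(d_i,d_j)=(0,0)$ and $(0,1)$, with constant $\theta$. It also proves \eqref{P0}, because $J\gtrsim\varrho$.

If $f$ has degree $1$, then $f$ is bounded and $\pa_zf$ has degree $0$. This gives the case $(1,0)$. The case $(1,-1)$ follows from
\[
\Lambda^{-1}(ff')=f\Lambda^{-1}f'-\Lambda^{-1}(\pa_zf\,\Lambda^{-1}f').
\]
In the case $(-1,1)$ write $f'=\varphi_0+\Lambda^{-1}\varphi_1$. The term with $\varphi_0$ is covered by the case $(0,0)$. For the other term, use the case $(0,1)$ and the last identity with the two factors exchanged. The constant is again $\theta$. The remaining pairs follow by complex interpolation between adjacent integer pairs.
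\end{proof}

\subsection{The velocity in terms of $g$}
For $u=\cU g$ define
\[
Z=-R\bar u^2,\qquad v=u-Ze_1,\qquad B=-\pa_x\E R^2u^2,\qquad A=\pa_yu-B.
\]
Thus $\bar v^1=\bar g^1$ and $\bar B=0$.

\begin{Lemma}\label{vel}
Let $\|g\|_\cG\le1$. Then the following quantities are $O(\omega^{-1/20})$:
\begin{align}
&\|v\|^+_{a,1}+\|A\|^-_\vt+\gamma\|u^2\|_{a-\vt,1-\vt}&&\text{for all }K,\label{V1}\\
&\gamma\big(\|u^2\|_{-b,0}+\|G+u^*\|_{-b,\vt}+\|u^I\|_{-b,\vt}+\|B\|_{1,1}\big)&&\text{for }K\ne0,\label{V2}\\
&\|u^2\|^+_{a,\vs}+\|u^3\|^+_{a,\vs}+\|Z\|_{b,\vs}+\|\pa_yZ\|_{b,\vs-1}+\|\pa_zZ\|_{b,\vs-1}&&\text{for }K=0.\label{V3}
\end{align}
\end{Lemma}

\begin{proof}
We omit the factor $\omega^{-1/20}$. Let $K\ne0$. By \eqref{GE} and \eqref{R1}, we have $\|G\|^+_{a,\vt}+\gamma^2\|RG\|_{a+1,\vt}\ls1$, with no loss in $\omega$. Lemma \ref{avg} and the second term of $E_{\ne}$ give
\[
\|u^2\|^+_{a,1}+\|u^*\|^+_{a,1}+\gamma\|u^2\|_{-b,0}+\gamma\|u^*\|_{-b,\vt}\ls1.
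\]
Since $a+b=1$, interpolation bounds $\gamma\|u^2\|_{a-\vt,1-\vt}$. Since $\gamma_*T^{-2}|k|/\kappa\ls J$, we also get $\|u^I\|^+_{a,1}+\gamma\|u^I\|_{-b,\vt}\ls1$. Next, \eqref{R1} gives
\[
\gamma\|Ru^2\|^+_{a,0}+\gamma^3\|R^2u^2\|_{a+1,0}+\gamma\|R(G+u^*)\|^+_{a,\vt}\ls1.
\]
By \eqref{GE}, this bounds $\|u\|^+_{a,1}$ and $\gamma\|B\|_{1,1}$. By \eqref{comm} and \eqref{dy},
\[
A=\pa_yu^I-\kappa\E R(G+u^*).
\]
Now \eqref{pm} bounds $\|A\|^-_\vt$, if we use \eqref{dy} for $\pa_yu^2$ and $\pa_yu^*$.

Let $K=0$. The bounds for $\bar u^2$ and $\bar u^3$ follow from \eqref{A1}. By \eqref{R1}, $Z$ and $R(\bar u^3-u^3_{00})$ are bounded in $\|\cdot\|^+_{a+1,\vs}$. Since $\pa_yZ=\pa_zR\bar u^3$ and $a+\frac12\ge b$, we obtain \eqref{V3}. Together with the definition of $E_0$, this implies \eqref{V1}.
\end{proof}

\section{Nonlinear interactions}

Let $\|g\|_\cG,\|\widetilde g\|_\cG\le1$, $u=\cU g$ and $\tu=\cU\widetilde g$. We write
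\[
u\cdot\na\tu=F_1+F_2+F_3,\qquad F_2=Z\pa_x\tu+\bar u^2\widetilde B+u^3_{\ne}\pa_z\widetilde Z\,e_1,\qquad F_3=\bar u\cdot\na\bar{\tu}.
\]
Then $F_1$ is the part of
\[
v^1\pa_x\tu+u^3\pa_z\widetilde v+u^2\widetilde A+u^2_{\ne}\widetilde B
\]
in which at least one factor is a nonzero mode. For $i=1,2$ and fixed $K$, summation over the pairs $(K_1,K_2)$ which contribute to $P_K$ gives
\begin{equation}\label{sum}
\sum\min(\omega,\omega_1,\omega_2)^{\frac12}(\omega_1\omega_2)^{-\frac1{20}}\gamma_i^{-1}\ls\omega^{\frac25}.
\end{equation}
To see this, treat separately $K_i\ll K$, $K_i\sim K$ and $K_i\gg K$.

\subsection{The main interactions involving nonzero modes}

\begin{Lemma}\label{F1}
We have $\|F_1\|_{-b,0}\ls\omega^{2/5}$. For $K=0$ the bound improves to $\omega^{2/5}\langle r\rangle^{-1}$.
\end{Lemma}

\begin{proof}
Let $d=0$ for the first component of $F_1$, and $d=1$ for the other two. We apply \eqref{P} to the four products with the respective degrees
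\[
(d_1,d_2)=(0,d),\quad(1,d-1),\quad(1-\vt,d-1+\vt),\quad(0,d).
\]
We use Lemma \ref{vel}, and $\|\pa_z\widetilde v\|^-_0\ls\|\widetilde v\|^+_{a,1}$.

The factor $\gamma_i^{-10}$ lets us replace the parameters $\gamma,\gamma_*$ of the other factor by those of the product, and it allows the summation \eqref{sum}. If the tame factor is a nonzero mode, it also supplies $\langle r\rangle^{-3/2}$. This gives the improvement for $K=0$, because both factors are then nonzero modes.

Split $\bar g^1=g_a+g_b$ as in $E_0$, and likewise for $\widetilde g$. If the tame factor has $d_i\le0$, and is a nonzero mode or comes from $g_a$, it carries $\langle r\rangle^{-1/2}$. In these cases we may replace $\Theta_i$ by $\gamma_*^{-1/2}$. It remains to check that the powers of $\gamma$ and $\gamma_*$ are bounded.

{\bf The first factor is tame.}
\begin{itemize}
\item For $g_b\pa_x\tu$ take $(\mu_1,\mu_2)=(b,a)$. There is no loss.
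\item For the rest of $v^1\pa_x\tu$ take $(a,a)$ if $\gamma\le T$. This gives $\gamma^{1/8-1/2}$. If $\gamma>T$, take $(a,a-\frac14)$. Interpolation between the two terms of $\|\tu\|^+_{a,1}$ gives
\[
T^{-1/2}\|\pa_x\tu\|_{a-1/4,1}\ls\gamma^{-1/4}\|\tu\|^+_{a,1},
\]
and we obtain $\gamma^{1/8-1/4}$.
\item For $u^3\pa_z\widetilde v$ and $u^2\widetilde A$ take $(a-\vt,a-\frac12)$. This gives $\gamma^{1/8+\vt-1/2}$.
\item For $u^2_{\ne}\widetilde B$ take $(-b,1)$ if $\gamma_2\le T$. This gives $\gamma^{9/8-1-1/2}$. If $\gamma_2>T$, then $J\sim1$ on the second factor. So $\widetilde B$ satisfies the estimate of $\widetilde A$, and we treat it as $\widetilde A$.
\end{itemize}

{\bf The second factor is tame.} The first component now carries the weight $\gamma_*$.
\begin{itemize}
\item For $v^1\pa_x\tu$ take $(a,a)$. The norm of $v^1$ contains $\gamma\gamma_*$, so we obtain $\gamma^{1/8-1}$.
\item For $u^3\pa_z\widetilde v$ and $u^2\widetilde A$ take $(a-\vt,a)$. The last two components give $\gamma^{1/8-1}$. In the first component $d_2\le0$, and we obtain $\gamma_*^{1/2}\gamma^{1/8-1}$, unless the tame factor comes from $\widetilde g_b$ or $\widetilde Z$. In that case take $\mu_2=b$, which gives $\gamma_*/\gamma$.
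\item For $u^2_{\ne}\widetilde B$ take $(-b,1)$. This gives $\gamma_*/\gamma$.\qedhere
\end{itemize}
\end{proof}

\subsection{Interaction between the streak and nonzero modes}
The functions $Z$ and $\bar u^2$ have degree $\vs$ rather than $0$, so $F_2$ needs another argument.

\begin{Lemma}\label{F2}
On each block, $F_2=F_2'+\sum_\delta F^\delta$, where $\delta$ runs over a subset of $\{2^{-j/4}:j\ge0\}$ and
\[
\|F_2'\|_{-b,0}\ls\omega^{\frac25},\qquad\|F^\delta\|_{-b,0}\ls\omega^{\frac25}\delta^{-\frac\vt2}.
\]
The spectrum of $F^\delta$ lies in $\{k\ne0,\ \varrho+\kappa\le C\delta,\ \eta\sgn k\le C\delta\}$.
\end{Lemma}

\begin{proof}
We treat the three terms of $F_2$ separately. In each of them the zero mode comes from one field and the nonzero mode from the other, so we can drop the tildes. Put $W=(u_{\ne},B)$. For any pair $W=(W_1,W_2)$ of vector fields let
\[
[W]_d=\omega^{\frac1{20}}\gamma\big(\|W_1\|_{-b,d}+\|W_2\|_{1,d}\big).
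\]
Our pair satisfies $[W]_1\ls1$.

Decompose $(Z,\bar u^2)$ smoothly in $l$ into pieces $(Z_\lambda,Y_\lambda)$ on which $J\sim\lambda$, with $\lambda$ dyadic and $\varrho\ls\lambda\le1$. Set
\[
\mathcal C_\lambda W=Z_\lambda\pa_xW_1+Y_\lambda W_2+W_1^3\pa_zZ_\lambda\,e_1.
\]
Apply \eqref{P} and \eqref{V3}, with the time indices $(b,-b)$ for the terms with $Z_\lambda$ and $(a,1)$ for the term with $Y_\lambda$. We get
\begin{equation}\label{C}
\|\mathcal C_\lambda W\|_{-b,0}\ls\omega^{\frac25}\lambda^{1-d-\vs}[W]_d\qquad(d=0,1).
\end{equation}
The pieces with $\lambda\sim1$ are put in $F_2'$. For the others $|l|\ls\lambda$. Let $\delta=\lambda^{1/4}$, $Q=\varphi(\kappa/\delta^3)$ and $\Pi=\varphi(\eta/\delta)$, where $\varphi\in C_c^\infty(-2,2)$ equals $1$ on $[-1,1]$. With $\mathcal Wf=(\E Rf,-\pa_x\E R^2f)$, we have
\[
W=(1-Q)W+(Qu^I_{\ne},0)+\mathcal W(1-\Pi)Qu^2_{\ne}+\mathcal W\Pi Qu^2_{\ne}.
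\]
By \eqref{V2}, the first two terms satisfy
\[
[(1-Q)W]_0\ls\delta^{-3},\qquad[(Qu^I_{\ne},0)]_1\ls\delta^{3(1-\vt)}\le\delta.
\]

The third term involves earlier times. In block $m$, the operators $\Pi$ and $Q$ have the thresholds $\delta_m=\delta\sigma_m/\sigma_n$ and $\delta^2\delta_m$. We can write $1-\Pi=\delta_m^{-1}\psi(\eta/\delta_m)\pa_y$, where $\psi$ has a bounded, rapidly decreasing kernel. A translation by $D$ in $y$ has norm $O(\langle D\rangle^b)$ for $|\cdot|_{-b}$. Hence \eqref{dy} gives
\[
\|(1-\Pi)Qu^2\|_{-b,0;m}\ls\delta_m^{-1-b}(\delta^2\delta_m)^{1-\vt}\|G+u^*\|_{-b,\vt;m}\ls\delta e^{\frac13|n-m|}\|G+u^*\|_{-b,\vt;m}.
\]
Since $\frac13<\frac25$, two applications of \eqref{R1}, with \eqref{GE} and \eqref{V2}, give $[\mathcal W(1-\Pi)Qu^2_{\ne}]_1\ls\delta$. By subtraction, $[\mathcal W\Pi Qu^2_{\ne}]_1\ls1$.

By \eqref{C}, the first three terms contribute $O(\omega^{2/5}\lambda^{-\vs}\delta)$. In the fourth we replace $(Z_\lambda,Y_\lambda)$ by $(\Pi Z_\lambda,\Pi Y_\lambda)$. By \eqref{V3} and $\pa_y\bar u^2=-\pa_z\bar u^3$, the error in this replacement gains the factor $\lambda/\delta\le\delta$. All these contributions are summable in $\lambda$, and we put them in $F_2'$.

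Let $F^\delta$ be the remaining term. Its norm is $O(\omega^{2/5}\lambda^{-\vs})$, and $\lambda^{-\vs}=\delta^{-\vt/2}$. It has the stated spectrum, because $R$ preserves the condition $\eta\sgn k\le2\delta$, and multiplication by a zero mode does not change $k$.
\end{proof}

\subsection{Interaction between zero modes}

\begin{Lemma}\label{F3}
We have $\|F_3^1\|_{-a,-1}\ls\omega^{2/5}$ and $\|F_3^2\|_{-a,0}+\|F_3^3\|_{-a,0}\ls\omega^{2/5}\varrho^{1/4}$.
\end{Lemma}

\begin{proof}
The components $\bar u^2,\bar u^3$ have degree $\vs\le1-\vs$, and the derivatives of $\bar{\tu}{}^1$ have degree $\vs-1$. So the first estimate is \eqref{P} with the degrees $(1-\vs,\vs-1)$. The second is \eqref{P0}.
\end{proof}

Since $u_{00}\cdot\na\tu_{00}=0$, the bounds of Lemmas \ref{F1} and \ref{F3} for the means gain the factor $e^{-\nu t_n}$.

\section{Global estimates}

The first two subsections prove Proposition \ref{bil}.

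\subsection{Estimate of $E_0$}
For $K=0$ we have $\omega=\ur$, so $(\ur_n/\ur_m)^\alpha\omega_m^{2/5}\le\ur_m^{1/15}$. Put $\mathsf e'_{nm}=e^{-\nu|t_n-t_m|}+e^{-\nu t_m}$; the second term accounts for the mean. By \eqref{R0} and Lemmas \ref{F1} and \ref{F3}, the last two components of $R(\bar F_1+F_3)$ are bounded in $\|\cdot\|^+_{a,0;n}$ by
\[
C\sum_{m\le n+3}\mathsf e'_{nm}\,\ur_m^{1/15}\big(\langle r_m\rangle^{-1}+\varrho_m^{1/4}\big).
\]
For the first component we take $g_a=R\bar F_1^1$ and $g_b=RF_3^1$. Since $1-a=b$, \eqref{R0} and \eqref{TJ} give
\[
\langle r_n\rangle^{\frac12}\|g_a\|^+_{a,-1;n}+\|g_b\|^+_{b,-1;n}\ls\sum_{m\le n+3}\mathsf e'_{nm}\,\ur_m^{1/15}\Big(\frac{\langle r_m\rangle}{\langle r_n\rangle}\Big)^{1/6}.
\]
Both sums are $O(1)$. Indeed, for $t_m\le1/\nu$ the numbers $r_m$ and $\sigma_m$ grow geometrically, and $\varrho_m=\sigma_m\le1$ once $r_m\ge1$. For $t_m\ge1/\nu$ the factors $\mathsf e'_{nm}$ are summable.

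\subsection{Estimate of $E_{\ne}$}
By \eqref{GE}, \eqref{R1} and \eqref{A3}, every field $g$ satisfies
\begin{equation}\label{Ene}
E_{\ne}(g)\ls\sup_{n,\ K\ne0}\|g\|^+_{a,0}.
\end{equation}
So \eqref{R2} with $d=0$ bounds the contributions of $F_1$ and $F_2'$.

Let $F^\delta$ come from block $m$, and put $g=R\chi_mF^\delta$. Since $J_m\ls\delta$ on the spectrum of $F^\delta$, \eqref{R2} and \eqref{R1} give
\[
\|g\|^+_{a,\vt;n}\ls\delta^{\frac\vt2}e^{-\frac1{12}|n-m|},\qquad\gamma_n^2\|RG\|_{a+1,0;n}\ls\delta^{-\frac\vt2}e^{-\frac1{12}|n-m|}.
\]
In block $n$, the function $RG$ satisfies the hypothesis of \eqref{A4} with the parameter $C\delta\sigma_n/\sigma_m$. Hence
\[
\omega_n^{\frac1{20}}\gamma_n\|\pa_x\cA RG\|_{-b,0;n}\ls\delta^{\frac\vt2}e^{-(\frac1{12}-\frac\vt2)|n-m|}.
\]
Summing over $\delta$ and $m$ completes the proof of Proposition \ref{bil}. \qed

\subsection{Pointwise bounds}\label{ptw}
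Let $u=\cU g$, where $g$ is the fixed point. Consider a rescaled time interval of unit length which starts in block $n$, at an original time $t\ge2$. On it define
\[
|f|_{(\ell)}=\sum_K(1+K)^{1/2}\sup_{y,z}\|P_Kf\|_{L^\ell_tL^2_x}.
\]
Then $|ff'|_{(2)}\ls|f|_{(4)}|f'|_{(4)}$. By Lemma \ref{vel}, every component satisfies $\|u^i\|_{a,1}\ls\epsilon\omega^{-1/20}$. By \eqref{Young}, Sobolev's inequality and $H^a\subset L^4$, the spatial derivatives of $u$ up to order five are $O(\epsilon)$ in $|\cdot|_{(4)}$.

With $\mathsf D=\pa_t+y\pa_x$ and $\Delta_T=\na_T\cdot\na_T$, the rescaled system reads
\[
\mathsf Du=\Delta_Tu-u^2e_1-u\cdot\na u-(T^{-2}\pa_x,\pa_y,\pa_z)\mathsf p,\qquad-\Delta_T\mathsf p=2\pa_xu^2+\sum_{i,j}\pa_i\pa_j(u^iu^j).
\]
The operators $T^{-1}\pa_x\na_T\Delta_T^{-1}P_K$ and $\na_T^3\Delta_T^{-1}(1-\Delta_T)^{-1}$ have uniformly bounded $L^1$ kernels. Therefore
\[
|\mathsf Du^1|_{(2)}+T^{-2}\big(|\mathsf Du^2|_{(2)}+|\mathsf Du^3|_{(2)}\big)\ls\epsilon.
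\]
The one-dimensional Sobolev inequality for $f^\sharp$ gives $\|f\|_{L^\infty}\ls|f|_{(2)}+|f|_{(2)}^{1/2}|\mathsf Df|_{(2)}^{1/2}$. Hence $|u^1|+T^{-1}(|u^2|+|u^3|)\ls\epsilon$ pointwise, and the same holds for the first derivatives. In the original variables this is \eqref{m1}.

For $u_{\ne}$, every term above contains a nonzero mode, for which $w$ supplies the factor $e^{-ct\sigma(t)}$. For $u-u_{00}$, it supplies $e^{-\nu t}$ in the same way. This proves \eqref{m2}. On $[1,2]$ the same argument, with $F_0$ added, shows that $\cU g$ is bounded.

\section{The initial layer}

We return to the original variables.

\begin{proof}[Proof of Proposition \ref{local}]
Put $u^\sharp=u(t,x+ty,y,z)$ and $\xi(t)=(k,\eta-kt,l)$. The mild formulation of \eqref{NS} is
\begin{equation}\label{mild}
u^\sharp(t)=M(t,0)u_0-\int_0^tM(t,t')\big(\mathbb P\dv(u\otimes u)\big)^\sharp(t')\,dt'.
\end{equation}
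Here $\mathbb P$ is the Leray projection, $M=M_0\exp(-\nu\int_{t'}^t|\xi|^2)$, and
\[
\pa_tM_0=\big[(2k|\xi(t)|^{-2}\xi(t)-e_1)\otimes e_2\big]M_0,\qquad M_0(t',t')=I.
\]
For $0\le t'\le t\le3$, the symbol $M_0$ is smooth and homogeneous of degree zero on $\R^3\setminus\{0\}$. It does not depend on $\xi$ when $k=0$. So the inhomogeneous Littlewood--Paley piece of $M$ at frequency $2^j$ has norm $O(e^{-c\nu(t-t')4^j})$ on every mixed Lebesgue space. The same bounds on $L^\infty$ give the uniqueness of bounded mild solutions. Also, $P_Kk\xi/|\xi|^2$ has a kernel bounded in $L^1$ uniformly in $K$. By the differential equation, so has $P_KM_0$.

{\bf The case $s<1$.} Here we only need $m:=\|u_0\|_X\le c\nu$. Let $\ell=\frac1p+\frac2q$ and $E_2=L^{2p}_yL^{2q}_{x,z}$. We have $0<s+\ell\le1$. Bernstein's inequality gives
\[
\|M(t,0)u_0\|_{E_2}\ls(\nu t)^{-\frac s2-\frac\ell4}m,\qquad\|M(t,t')(\mathbb P\dv f)^\sharp\|_{E_2}\ls(\nu(t-t'))^{-\frac12-\frac\ell4}\|f\|_E.
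\]
Since $s+\frac\ell2<1$, \eqref{mild} is a contraction in a ball of radius $O(m)$ for the norm $\sup_{t\le3}(\nu t)^{s/2+\ell/4}\|u\|_{E_2}$.

We have $\sqrt{\nu t}-\sqrt{\nu t'}\le\sqrt{\nu(t-t')}$. So the same estimates hold for the translates $u^\sharp(t,\cdot+\sqrt{\nu t}\,\zeta)$, uniformly for complex $|\zeta|\le200$, and we include these translates in the norm. The mean value property then gives the $L^\infty$ bound.

The translates of $u\otimes u$ are $O((\nu t)^{-(1+s)/2}m^2)$ in $E$. The operator in the integral of \eqref{mild} maps $E$ to $E$ with norm $O((\nu(t-t'))^{-1/2})$, and $E$ to $X^s_{p,q}$ with norm $O((\nu(t-t'))^{-(1-s)/2})$. Together with the bound on $P_KM_0$, this proves the estimates for $f=u$.

For $1\le t\le2$ the translates of $u\otimes u$ are $O(\nu^{(1-s)/2}m)$ in $E$. Cauchy's inequality and $\|e^{\lambda^2\Delta}\na\|_{E\to E}\ls\lambda^{-1}$ now give the estimates for $f=u\cdot\na u$.

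{\bf The case $X=bmo^{-1}$.} Let
\[
\|u\|_{\mathcal K}=\sup_{t\le3}\sqrt{\nu t}\,\|u(t)\|_{L^\infty}+\sup_{t\le3}\sup_{B}\Big(\frac\nu{|B|}\int_0^t\!\!\int_B|u|^2\Big)^{1/2},
\]
where $B$ is a ball of radius $\sqrt{\nu t}$. Koch and Tataru \cite{KT} proved that
\[
\|e^{\nu t\Delta}u_0\|_{\mathcal K}\ls\|u_0\|_{bmo^{-1}},\qquad\Big\|\int_0^te^{\nu(t-t')\Delta}\mathbb P\dv(u\otimes\tu)\,dt'\Big\|_{\mathcal K}\ls\nu^{-1}\|u\|_{\mathcal K}\|\tu\|_{\mathcal K}.
\]
The symbol acting on $u^\sharp\otimes u^\sharp$ in \eqref{mild} differs from the one in this estimate by a symbol whose derivatives of order $j$ are $O(t|\xi|^{1-j}e^{-c\nu(t-t')|\xi|^2})$. The kernel of the difference is therefore $O(t(\sqrt{\nu(t-t')}+|\cdot|)^{-4})$.

Use the first part of the norm for $t'>t/2$ and the second part for $t'<t/2$. The difference of the two integrals is then at most $Ct(\nu t)^{-1/2}\nu^{-1}\|u^\sharp\|^2_{\mathcal K}$ pointwise. Since $bmo^{-1}\subset X^1_{\infty,\infty}$, the two linear terms differ by at most $Ct(\nu t)^{-1/2}m$, where again $m=\|u_0\|_X$. The function $t(\nu t)^{-1/2}$ has norm $O(1)$ in $\mathcal K$. Hence \eqref{mild} has a solution with $\|u^\sharp\|_{\mathcal K}\ls m$.

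For $\lambda\ge\sqrt{\nu t}$, applying $e^{\lambda^2\Delta}$ turns the kernel in \eqref{mild} into one of size $O((\lambda+|\cdot|)^{-4})$. The second part of the norm then gives $\|u(t)\|_{X^1_{\infty,\infty}}\ls m$.

By interpolation, $\|u(\frac12)\|_{X^{1/2}_{\infty,\infty}}\ls\nu^{-1/4}m\le c_0\nu$. We apply the previous case from time $\frac12$. It shows that the complex translates of $u$ are $O(\nu^{-1/2}m)$ in $L^\infty$ for $1\le t\le2$. The estimates for $u\cdot\na u$ follow as before.
\end{proof}

\begin{proof}[Proof of Proposition \ref{data}]
Since $p\ge2$ and $2\le q_0\le q$, the inequalities of Minkowski and H\"older give $|f|_0\ls\sigma^{-1/p}\sup_t\|f\|_E$, when $f$ is supported in a block and the intervals in $y$ have length $\sim\sigma$.

First regard all three components of $RF_0$ as scalars of type $0$. For $n\le10$ use \eqref{R0} and the bound for the complex translates in Proposition \ref{local}. By Cauchy's inequality, this bound controls $w$ and all the rescaled derivatives.

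For $n>10$ use Step 3 of the proof of Proposition \ref{R}. The Gaussian in \eqref{far} absorbs $w(t')$, and it also allows us to factor out $e^{c\sigma_n^2\Delta}$ acting on $F_0$. The same holds for the mean. Moreover $\|e^{c\sigma_n^2\Delta}P_KF_0\|_E\ls\sigma_n^{-s}\|u_0\|_X$. In both cases, since $r=\sigma^3/\nu$,
\[
\|RF_0^i\|^+_{a,0;n}\ls\nu^{-1}\ur_n^\alpha\,\sigma_n^{-s-\frac1p}\|u_0\|_X\le\nu^{-1-\alpha}\|u_0\|_X=\epsilon.
\]
The actual norm of the first component contains the multiplier $\gamma_*/(TJ)$. This is $O(1)$, and it is $O(\langle r\rangle^{-1})$ for $K=0$. So $E_0\ls\epsilon$, and \eqref{Ene} gives $E_{\ne}\ls\epsilon$.
\end{proof}

\section{Optimality of the exponents}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $m_\pm=\nu^{-1/3}\pm1$, $\psi_\pm(t)=2\pi(x+(m_\pm-t)y\pm z)$ and
\[
\phi=\nu^{4/3}\sum_\pm\Big(-\frac{m_\pm}2,\ 1,\ \mp\frac{m_\pm}2\Big)\cos\psi_\pm(0).
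\]
This field is divergence free. It has amplitude $O(\nu)$ and frequency $\sim\nu^{-1/3}$, so its norms are as stated.

Our construction works for complex data, and its fixed points depend holomorphically on the data. Apply it with $X=L^\infty$ to $u_0=\epsilon\phi$, for complex $\epsilon$ in a disc independent of $\nu$. By \eqref{m1} and Cauchy's inequality,
\begin{equation}\label{Taylor}
u(1/\nu)=\epsilon u_{(1)}(1/\nu)+\epsilon^2u_{(2)}(1/\nu)+O(|\epsilon|^3)\quad\text{in }L^\infty,
\end{equation}
uniformly in $\nu$. Here $u_{(1)}$ is the linear solution, and $u_{(2)}$ is the linear response to the force $-\dv(u_{(1)}\otimes u_{(1)})$.

The equations of Section 2.2 give $u_{(1)}=\sum_\pm U_\pm(t)\cos\psi_\pm(t)$. To describe the amplitudes, put $D_\pm=2+(m_\pm-t)^2$ and $H_\pm=\nu^{4/3}D_\pm(0)\exp(-4\pi^2\nu\int_0^tD_\pm)$. Then
\[
U_\pm^2=\frac{H_\pm}{D_\pm},\qquad U_\pm^1=-\frac{H_\pm}2\Big(\int_0^t\frac{dt'}{D_\pm}+\frac{m_\pm-t}{D_\pm}\Big),\qquad U_\pm^3=\pm\frac{H_\pm}2\Big(\int_0^t\frac{dt'}{D_\pm}-\frac{m_\pm-t}{D_\pm}\Big).
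\]
In particular $|U_\pm|\ls\nu^{2/3}e^{-c\nu t^3}$. For $\tau\ne1$, as $\nu\to0$,
\[
\nu^{-2/3}U^3_\pm(\nu^{-1/3}\tau)\to\pm\frac\pi{2\sqrt2}H(\tau)1_{\tau>1},\qquad H(\tau)=\exp\Big(-4\pi^2\int_0^\tau(1-\tau')^2d\tau'\Big).
\]

Let $\psi=\psi_+-\psi_-=4\pi(y+z)$. Up to a function of $t$, the $x$-average of $u^i_{(1)}u^j_{(1)}$ is $S^{ij}\cos\psi$, where $S^{ij}=\frac12(U_+^iU_-^j+U_-^iU_+^j)$. Hence $\bar u_{(2)}=(V_1,V_2,-V_2)\sin\psi$, where $V_1(0)=V_2(0)=0$ and
\[
\dot V_2+32\pi^2\nu V_2=2\pi(S^{22}-S^{33}),\qquad\dot V_1+32\pi^2\nu V_1=-V_2+4\pi(S^{12}+S^{13}).
\]
We have $|S^{ij}|\ls\nu^{4/3}e^{-c\nu t^3}$ and $\int|S^{22}|dt\ls\nu^{4/3}$. By Duhamel's formula and dominated convergence,
\[
V_1(1/\nu)\to-\frac{\pi^3}4e^{-32\pi^2}\int_1^\infty H(\tau)^2d\tau\ne0\qquad(\nu\to0).
\]
Since $\bar u_{(1)}=0$, the $x$-average of \eqref{Taylor} gives $\|u(1/\nu)\|_{L^\infty}\ge2c\epsilon^2-C\epsilon^3$ for small $\nu$. This proves the theorem.
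\end{proof}

\end{document}
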